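\documentclass[aps,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\begin{document}

\title{\bf The edge switch transformation distinguishes the symmetry classes of large microwave networks}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the distribution $P(\Delta N)$ of the spectral shift caused by an edge switch in large, randomly wired quantum graphs and lossless microwave networks with reflectionless joints. For a typical individual network with rationally independent edge lengths we prove that $P(0)$ tends to $2/\pi$ if time-reversal invariance is preserved and to $1/2+2/\pi^2$ if it is violated. The remaining weight is shared equally by $\Delta N=\pm1$. Thus the edge switch does distinguish the two classes, although both have level-1 interlaced spectra and gave similar distributions in the four-vertex networks of [V. Yunko, M. Bia{\l}ous, and L. Sirko, arXiv:2010.15397]. The result follows from a proof that the scattering matrices of these networks converge to Dyson's circular ensembles. We also deduce that their level statistics on the scale of the mean spacing converge to those of the Gaussian orthogonal or unitary ensemble, as conjectured by Bohigas, Giannoni and Schmit.
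\end{abstract}

\maketitle

\section{Introduction}

Quantum graphs are a standard model of quantum chaos \cite{Kottos}, and networks of coaxial cables realize them in the laboratory \cite{Hul}. By the Bohigas--Giannoni--Schmit conjecture \cite{BGS}, the levels of a large, well connected graph should fluctuate like those of the Gaussian orthogonal ensemble (GOE, $\beta=1$) when time-reversal invariance holds, and like those of the Gaussian unitary ensemble (GUE, $\beta=2$) when it does not. The corresponding models for scattering matrices are the circular ensembles COE and CUE \cite{Blumel}.

In an edge switch two edges exchange one end each. The total length $\mathcal L$ is unchanged, so the counting functions $N(k)$ and $\tilde N(k)$ before and after the switch have the same Weyl term $\mathcal Lk/\pi$, where $k$ is the wave number. Their difference $\Delta N=N-\tilde N$ is the spectral shift. Aizenman, Schanz, Smilansky and Warzel \cite{ASSW} proved that $|\Delta N|\le1$, also in a magnetic field, which means that the spectra are level-1 interlaced. A trace formula for $\Delta N$ was given in Ref.~\cite{SS}, and an index formula for general changes of boundary conditions in Ref.~\cite{BCLS}.

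Yunko, Bia{\l}ous and Sirko \cite{YBS} observed the interlacing in tetrahedral networks with and without a circulator. The two measured distributions $P(\Delta N)$ were close, which suggested that the switch may be unable to separate GOE from GUE systems (see also the review \cite{Review}). To our knowledge $P(\Delta N)$ has so far been obtained for chaotic graphs only experimentally or numerically. The random matrix calculations of Refs.~\cite{AM,DSSW} concern other perturbations.

The aim of this paper is to calculate $P(\Delta N)$ without assuming that random matrix theory applies. For large networks of reflectionless joints we prove that it converges to
\begin{equation}\label{main}
\begin{array}{lll}
\beta=1:\quad & P(0)=\dfrac2\pi\simeq0.637, & P(\pm1)=\dfrac12-\dfrac1\pi\simeq0.182,\\[3mm]
\beta=2:\quad & P(0)=\dfrac12+\dfrac2{\pi^2}\simeq0.703,\quad & P(\pm1)=\dfrac14-\dfrac1{\pi^2}\simeq0.149 .
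\end{array}
\end{equation}

We also prove that these networks have GOE and GUE level statistics. For quantum graphs such universality has been derived by field-theoretic methods \cite{GA}, which fall short of a proof \cite{BG}. The closest rigorous result is due to Maltsev and Osman \cite{MO}. They obtained the GOE variance of smooth statistics, over windows of many more than $n^{2/3}$ levels, for random regular graphs with $n$ equi-transmitting vertices \cite{HSW}. For adjacency matrices of random regular graphs, GOE bulk universality was proved recently \cite{HHW,OAI}, also with weak diagonal disorder. Those theorems cover neither incommensurate edge lengths nor violated time-reversal invariance.

Our proof adapts the entropy method by which Backhausz and Szegedy \cite{BS} showed that eigenvectors of random regular graphs are Gaussian. As in the work of He, Huang and Wang \cite{HHW}, the resulting rotation invariance is then combined with an exact invariance of the model. They use switchings and loop equations. We use the phase of a single cable, which identifies the law of the scattering matrix directly.

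\section{Theory}

\subsection{The spectral shift of an arbitrary network}

Label the ports of all joints (vertices) by $h=1,\dots,B$, and let $e_h$ be the standard basis of $\C^B$. A cable (edge) of length $L_h=L_{\bar h}$ connects $h$ to a port $\bar h$. Let $\Pi$ be the permutation matrix of $h\mapsto\bar h$, and let $\Sigma$ be the direct sum of the unitary, $k$-independent scattering matrices of the joints. The spectrum consists of the zeros of $\det[1-U(kL)]$ \cite{Kottos}, where
\[
U(\theta)=e^{i\theta}\Pi\Sigma,\qquad \theta={\rm diag}(\theta_h),\quad\theta_h=\theta_{\bar h}.
\]
Let $\psi_j$ be orthonormal eigenvectors of $U$ and $\alpha_j\in[0,2\pi)$ their eigenphases. The function
\begin{equation}\label{count}
\mathcal N(\theta)=\frac1{2\pi}\Big[\sum_h\theta_h+\sum_j(\pi-\alpha_j)\Big]
\end{equation}
changes only when an eigenvalue of $U$ passes through $1$, and it grows by one at each counterclockwise passage. Hence $N(k)=\mathcal N(kL)$ is the counting function, with a particular choice of its additive constant.

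For rationally independent lengths, $kL$ is equidistributed on the torus of edge phases. Averages over $k\in[0,k_{\max}]$, $k_{\max}\to\infty$, of bounded, almost everywhere continuous functions of the phases then equal averages $\langle\cdot\rangle$ over independent uniform phases \cite{Barra}. All distributions over $k$ are meant in this sense. We often use the fact that a common shift of the phases, $U\to e^{i\phi}U$, preserves $\langle\cdot\rangle$.

Suppose that $1$ is not an eigenvalue of $U$. For a matrix $Q$ with orthonormal columns define the Hermitian matrix
\[
K_Q=-iQ^*\frac{1+U}{1-U}\,Q=\sum_j\cot\frac{\alpha_j}2\;Q^*\psi_j\psi_j^*Q .
\]
For $0<\phi<2\pi$ the equation $e^{i\phi QQ^*}Ux=x$ reads $(1-U)x=(1-e^{-i\phi})QQ^*x$. Its solutions correspond one to one, through $y=Q^*x$, to those of
\begin{equation}\label{cross}
K_Q\,y=-\cot(\phi/2)\,y .
\end{equation}
At such a $\phi$ an eigenvalue of $e^{i\phi QQ^*}U$ passes through $1$ with angular velocity $|y|^2/|x|^2>0$.

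Now exchange the cable ends at two ports $h_1,h_2$ on different edges. Put $q_1=(e_{h_1}-e_{h_2})/\sqrt2$, $q_2=e^{i\theta}\Pi q_1$ and $Q=(q_1,q_2)$.

\medskip\noindent{\bf Proposition.} {\it Away from the two spectra,
\begin{equation}\label{index}
\Delta N=1-n_-(K_Q),
\end{equation}
where $n_-$ is the number of negative eigenvalues. For rationally independent lengths, $P(\Delta N)$ does not depend on the lengths, and $P(1)=P(-1)$.}

\medskip\noindent{\it Proof.} The switch replaces $\Sigma$ by $\tau\Sigma\tau$, where $\tau=1-2q_1q_1^*$. Since $q_1\perp q_2$, the new matrix $\tilde U$ obeys
\[
\tau\tilde U\tau=(1-2q_1q_1^*)(1-2q_2q_2^*)U=e^{i\pi QQ^*}U .
\]
As $\phi$ goes from $0$ to $\pi$, the phase of $\det(e^{i\phi QQ^*}U)$ grows by $2\pi$. By Eq.~(\ref{cross}), $n_-(K_Q)$ eigenvalues pass through $1$. Thus $\sum\tilde\alpha_j-\sum\alpha_j=2\pi[1-n_-(K_Q)]$, which is Eq.~(\ref{index}). Finally, $\Delta N$ is a function on the torus with values in $\{0,\pm1\}$. Its mean vanishes because both sums of eigenphases have mean $\pi B$. $\square$

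\medskip
Equation (\ref{index}) is a scattering version of the index formulas of Refs.~\cite{ASSW,BCLS}, and it allows circulators. Counting from the bottom of the spectrum could change $\Delta N$ by a constant. Whenever the bound of Ref.~\cite{ASSW} applies and $P(1)>0$, that constant must be zero.

\subsection{Large networks of reflectionless joints}

Fix a $d\times d$ unitary matrix $\sigma$ such that
\begin{equation}\label{matched}
\sigma_{ii}=0,\qquad|\sigma_{ij}|<1\quad\hbox{for all }i,j .
\end{equation}
Such a joint splits every incoming wave and reflects none of it. Set $\beta=1$ if $\sigma=\sigma^T$ and $\beta=2$ otherwise. Examples are all equi-transmitting matrices \cite{HSW} with $d>2$, and
\begin{equation}\label{hybrid}
\sigma=\begin{pmatrix}0&H\\H^*&0\end{pmatrix},\qquad
H=\frac1{\sqrt2}\begin{pmatrix}e^{i\xi}&e^{i\xi}\\1&-1\end{pmatrix}.
\end{equation}
For $\xi=0$ this is the ideal hybrid coupler. For $\xi\notin\pi\mathbb Z$ one arm contains a non-reciprocal phase shifter. Being Hermitian, the matrix (\ref{hybrid}) defines a self-adjoint vertex condition for the Laplacian.

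Take $n$ copies of the joint, with $B=dn$ even, and pair their ports uniformly at random. Choose ports $h_1,\dots,h_m$ independently and uniformly. They lie on different edges with probability $1-O(1/n)$. Unplug the cables at these ports, and attach leads to the $m$ free ports and the $m$ free cable ends. Let $S(k)$ be the resulting $2m\times2m$ scattering matrix.

\medskip\noindent{\bf Theorem.} {\it The following limits hold as $n\to\infty$, in probability with respect to the pairing and the chosen ports, and uniformly in the rationally independent lengths.

(a) For each $m\ge2$, the distribution of $S(k)$ over $k$ converges weakly to ${\rm COE}(2m)$ if $\beta=1$ and to ${\rm CUE}(2m)$ if $\beta=2$.

(b) For the switch at $h_1,h_2$, the distribution $P(\Delta N)$ converges to Eq.~(\ref{main}).

(c) Suppose that no length exceeds a fixed multiple $C_1$ of the mean length, and fix $x_1,\dots,x_q>0$. The joint distribution over $k$ of $N(k+\pi x_l/\mathcal L)-N(k)$, $l=1,\dots,q$, converges to that of the numbers of points in $[0,x_l]$ of the unit-density bulk process of the GOE ($\beta=1$) or GUE ($\beta=2$).}

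\medskip
No average over networks is taken in these distributions. The theorem also holds for simple graphs, because the pairing is simple with probability bounded away from zero.

From now on the phases are uniform, and $\E$ includes the pairing and the chosen ports. For $0\le\rho<1$ put $R=(1-\rho U)^{-1}$ and $\eta=1-\rho$. If the set of ports $A$ is a union of edges, the Schur complement formula gives
\begin{equation}\label{schur}
\begin{gathered}
R_{AA}=(1-e^{i\theta}\Pi S_A)^{-1},\\
S_A=\rho\Sigma_{AA}+\rho^2\Sigma_{AA^c}\big(\Pi e^{-i\theta}-\rho\Sigma_{A^cA^c}\big)^{-1}\Sigma_{A^cA},
\end{gathered}
\end{equation}
with $e^{i\theta}\Pi$ restricted to the appropriate block. The matrix $S_A$ describes the damped network without the cables in $A$. It depends neither on their phases nor on how they pair the ports of $A$. It is symmetric if $\sigma$ is.

Take $A=(h_1,\bar h_1,\dots,h_m,\bar h_m)$. On each pair $(h_j,\bar h_j)$ define the blocks
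\[
G=\begin{pmatrix}1&0\\0&e^{i\theta_{h_j}}\end{pmatrix},\qquad
T=\frac1{\sqrt2}\begin{pmatrix}1&1\\-i&i\end{pmatrix}.
\]
Then $S=GS_AG$ at $\rho=1$, for almost all phases. Define the isometry $E$ by $E^*x=TG^*x_A$, and put $K=K_E$. Using $G^*e^{i\theta}\Pi=\Pi G$ and $T\Pi=\bar T$ in Eq.~(\ref{schur}), we find
\begin{equation}\label{V}
V:=(iK-1)(iK+1)^{-1}=\bar TS\bar T^{T}.
\end{equation}
It therefore suffices to prove (a) for $V$.

To obtain statements about individual networks we use two independent phase vectors, called replicas, on the same pairing and with the same chosen ports. The two lemmas below are proved in the appendices.

\medskip\noindent{\bf Lemma 1.} {\it For fixed $m$, $R_{AA}\to1$ in probability along any sequence with $B\eta\to\infty$.}

\medskip\noindent{\bf Lemma 2.} {\it Fix $p$, assign each column of a $B\times p$ matrix to a replica, and let $U$ act on it with the phases of that replica. Let $X$ depend on the pairing and the phases, and satisfy $\|X\|^2\le pB$ and $\|UX-X\|^2\le\epsilon_nB$ in the Frobenius norm, with $\epsilon_n\to0$. Let $a_h,b_h\in\C^p$ be the rows of $X$ and $\Sigma X$, and put $(c_h,s_h)=T(a_h,b_h)$.

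Then the empirical law of $(c_h,s_h)$ approaches, weakly and in probability, the set of centered, possibly degenerate Gaussian laws on $\C^{2p}=\mathbb R^{4p}$ with the following properties. The vectors $c$ and $s$ are independent and identically distributed, and the two replicas are independent. If $\beta=2$, then $ic$ has the same law as $c$.}

\medskip
Let $(V^{(1)},V^{(2)})$ be any subsequential limit in law of the matrices (\ref{V}) of the two replicas. We show that its law has two invariances, each of which can be applied to one replica alone.

{\it Rotations.} The matrix $F=2R-1$ has the eigenvalues $F_1(\alpha_j)+iF_2(\alpha_j)$, where
\[
F_1(\alpha)=\frac{1-\rho^2}{|1-\rho e^{i\alpha}|^2},\qquad
\omega(\alpha):=\cot\frac\alpha2-F_2(\alpha)=\frac{\eta}{1+\rho}\cot\frac\alpha2\;F_1(\alpha).
\]
In this paragraph take $\alpha_j\in(-\pi,\pi]$ and $\eta=\ell/B$. For $|\alpha|>\ell\eta$ we have $|\omega|\le2F_1/\ell$. Hence
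\begin{equation}\label{trunc}
\Big\|K-\sum_{|\alpha_j|\le\ell^2/B}\omega(\alpha_j)E^*\psi_j\psi_j^*E\Big\|
\le\|{\rm Im}\,E^*FE\|+\frac2\ell\,\|{\rm Re}\,E^*FE\|,
\end{equation}
where Re and Im denote Hermitian parts. By Lemma 1 the right side tends to zero in probability when $n\to\infty$ and then $\ell\to\infty$.

The mean density of eigenphases is exactly $B/2\pi$. So, for fixed $\ell$, the number of terms in the sum and the numbers $\omega(\alpha_j)/B$ are bounded in probability. Take the vectors $\sqrt B\psi_j$ in the sums of both replicas as the columns of $X$. Pad each replica with zeros, or truncate it, to a large fixed number of columns. Outside an event of arbitrarily small probability, the sum in Eq.~(\ref{trunc}) for each replica equals $Y\Gamma Y^*$. Here $Y=E^*X$ is restricted to that replica, and $\Gamma$ is diagonal, bounded in probability and independent of the chosen ports.

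The rows of $Y$ are $c_{h_j},s_{h_j}$ up to vanishing errors, since $(UX)_{\bar h}=e^{i\theta_h}b_h$. Given the network and its phases, these $m$ pairs are independent samples from the empirical law in Lemma 2. Pass to a joint limit of that law and of both matrices $\Gamma$. Conditionally on these, the two matrices $Y$ are independent, and each has $2m$ independent, identically distributed, centered Gaussian rows. The rows are circular if $\beta=2$. Since $V$ is a Lipschitz function of $K$, Eq.~(\ref{trunc}) shows that the limit law is invariant under
\begin{equation}\label{rot}
V\to WVW^*,\qquad W\in O(2m)\ \ (\beta=1),\qquad W\in U(2m)\ \ (\beta=2).
\end{equation}

{\it The phase of one cable.} Adding $2\phi$ to the phase of the edge of $h_1$ preserves the law for every $n$. It maps $S$ to $DSD$, with $D={\rm diag}(1,e^{2i\phi},1,\dots,1)$. The matrix $\bar TDT^T$ is $e^{i\phi\Phi}$ times a real rotation of the first two coordinates, where $\Phi={\rm diag}(1,1,0,\dots,0)$. In view of Eq.~(\ref{rot}), the limit law is invariant under
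\begin{equation}\label{phase}
V\to e^{i\phi\Phi}Ve^{i\phi\Phi}.
\end{equation}

\subsection{Networks with preserved time-reversal invariance}

For $\beta=1$ the matrices $V^{(1)},V^{(2)}$ are symmetric and unitary. Consider the closed group of unitary $W$ for which $V^{(1)}\to WV^{(1)}W^T$ preserves their joint law. By Eqs.~(\ref{rot}) and (\ref{phase}), its Lie algebra contains the real antisymmetric matrices and $i$ times every real projector of rank two. For $m\ge2$ these projectors span the real symmetric matrices, so the group is $U(2m)$.

The COE is the only law on symmetric unitary matrices with this invariance. Hence $V^{(1)}$ and $V^{(2)}$ are independent COE matrices. For a real continuous function $f$, both $\E\langle f(V)\rangle$ and $\E\langle f(V)\rangle^2$ therefore converge, to the COE mean of $f$ and to its square. This proves (a).

For (b) we use a theorem of Hua, see Ref.~\cite{Brouwer}. If $V$ belongs to a circular ensemble and $K$ is related to it by Eq.~(\ref{V}), then every principal submatrix of $K$ corresponds to the circular ensemble of the smaller size with the same $\beta$.

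The plane spanned by $q_1,q_2$ has an orthonormal basis of fixed real combinations of the columns of $E$. Thus in the limit the eigenvalues of $K_Q$ are $\cot(\gamma_1/2)$ and $\cot(\gamma_2/2)$, where $\gamma_1,\gamma_2\in(0,2\pi)$ have a density proportional to $|\sin\frac{\gamma_1-\gamma_2}2|^\beta$. By Eq.~(\ref{index}), $\Delta N=1$ when both angles lie in $(0,\pi)$. The boundary of this event has probability zero, so
\begin{equation}\label{integral}
P(\pm1)\longrightarrow\frac{2\int_0^\pi(\pi-t)\sin^\beta(t/2)\,dt}{2\pi\int_0^{2\pi}\sin^\beta(t/2)\,dt}.
\end{equation}
For $\beta=1$ this equals $(4\pi-8)/8\pi=1/2-1/\pi$.

\subsection{Networks with violated time-reversal invariance}

For $\beta=2$, follow the map (\ref{phase}) by conjugation with $e^{i\phi\Phi}$. This gives invariance under $V\to e^{2i\phi\Phi}V$. By Eq.~(\ref{rot}), $\Phi$ may be replaced by any complex projector of rank two. These span the Hermitian matrices, so the joint law is invariant under left multiplication of either replica by any element of $U(2m)$. The replicas are thus independent CUE matrices, and (a) follows as before. Equation (\ref{integral}) now gives $(\pi^2/2-2)/2\pi^2=1/4-1/\pi^2$, which completes the proof of (b).

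In Ref.~\cite{YBS} the two switched cables had a common vertex. Equation (\ref{main}) also covers this arrangement for the joints (\ref{hybrid}), if the cables start at ports $1,2$ of a randomly chosen joint and their far ends are exchanged. To see this, let $u_1,\dots,u_4$ be the ports connected to that joint. Deleting it and pairing $u_1$ with $u_3$ and $u_2$ with $u_4$ gives a uniform network of $n-1$ joints with two uniformly chosen edges. The deleted joint only mixes two of the four channels by an independent unitary matrix, and this preserves the circular ensemble.

\subsection{Level statistics}

To prove (c) we show that a small change of $k$ can be imitated by changing the phases of $m$ cables.

Let $w$ be a real vector on the edges, regarded also as a diagonal matrix. Follow analytic branches $\alpha_j(t)$ of the eigenphases along $\theta+tw$, $0\le t\le1$. After a common phase shift $\phi$, the increment of $\mathcal N$ is
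\[
\sum_j\Big(\Big\lfloor\frac{\alpha_j(1)+\phi}{2\pi}\Big\rfloor-\Big\lfloor\frac{\alpha_j(0)+\phi}{2\pi}\Big\rfloor\Big).
\]
The mean over $\phi$ of its modulus is at most $\sum_j\int_0^1|\alpha_j'(t)|\,dt/2\pi$. Translation invariance on the torus then gives
\begin{equation}\label{flow}
\big\langle|\mathcal N(\theta+w)-\mathcal N(\theta)|\big\rangle\le\frac1{2\pi}\Big\langle\sum_j|\psi_j^*w\psi_j|\Big\rangle .
\end{equation}
Any eigenbasis may be used here, because the multiplicities are locally constant outside a null set of $\theta$.

Next we control the large eigenvector components. Put
\[
\tau_M=\frac1B\sum_{h,j}|\psi_j(h)|^2\,\mathbf 1\{|\psi_j(h)|^2>M/B\}.
\]
For each $h$ at most $B/M$ indices $j$ contribute. Integrate $\sum_j|\psi_j(h)|^2F_1(\alpha_j+\phi)$ over the union of the arcs $|\alpha_j+\phi|\le\eta$ belonging to these indices. Since $F_1(\alpha)\ge1/2\eta$ for $|\alpha|\le\eta$, we obtain
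\[
\E\tau_M\le2\eta B/M+2\pi\,\E|{\rm Re}\,F_{h_1h_1}-1| .
\]
The variable ${\rm Re}\,F_{h_1h_1}$ is nonnegative with mean one, so its convergence to $1$ in Lemma 1 holds also in the mean. Choosing $\eta B=\sqrt M$ gives
\begin{equation}\label{UI}
\lim_{M\to\infty}\limsup_{n\to\infty}\E\tau_M=0 .
\end{equation}

Now sample $h_1,\dots,h_m$ independently with probabilities $L_h/2\mathcal L\le C_1/B$. Let $u'$ add $\pi x/m$ to each sampled edge. Its mean is $u=\pi xL/\mathcal L$. Apply Eq.~(\ref{flow}) to $w=u-u'$ and average over the sample. Components with $|\psi_j(h)|^2\le M/B$ are estimated by the standard deviation of a sample mean, and the others by twice their mean. The integers $\mathcal N(\theta+u)-\mathcal N(\theta)$ and $\mathcal N(\theta+u')-\mathcal N(\theta)$ therefore differ with probability at most
\begin{equation}\label{err}
x\big(M/\sqrt m+2C_1\langle\tau_M\rangle\big).
\end{equation}

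The first integer is the count in (c). By Eq.~(\ref{cross}), for distinct edges and $x<2m$ the second is the number of eigenphases of $V$ in $[-\pi x/m,0)$, an arc of $x$ mean spacings. Part (a) applies to the present sample, whose density with respect to the uniform one is at most $C_1^m$. As $m\to\infty$, the counts of the circular ensembles converge jointly to those of the bulk GOE or GUE process \cite{Mehta}. Use the same sample for all $x_l$, and let $n$, then $m$, then $M$ tend to infinity. Equations (\ref{UI}) and (\ref{err}) give (c), uniformly in the lengths.

\section{Conclusions}

For large random networks of reflectionless joints we proved that the spectral shift under an edge switch has the limit distribution (\ref{main}). It is independent of the lengths, of the degree and of the details of the joint. Its variance is $1-2/\pi\simeq0.363$ with time-reversal invariance and $1/2-2/\pi^2\simeq0.297$ without it. The interlacing level is the same in both classes, but $P(\Delta N)$ separates them, and no unfolding of the spectra is needed. We also proved that typical individual networks of this kind have circular-ensemble scattering matrices and GOE or GUE level statistics.

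The proof gives no rate of convergence, and it relies on the absence of backscattering. For Neumann joints, such as those of Ref.~\cite{YBS}, the Proposition holds, but we do not claim the values (\ref{main}).

\appendix
\section{Proof of Lemma 1}

We use local resampling and continuity in $\eta$, as is done in local laws for regular graphs \cite{BHY}. Put $\epsilon=(B\eta)^{-1/2}\le1$. Constants $C$ do not depend on $n$ or $\eta$. Three facts are needed.

(i) Since ${\rm Re}\,R\ge1/2$, every principal block of $R$, and every block-diagonal part of it, has an inverse of norm at most $2$. By Eq.~(\ref{schur}), $e^{i\theta}\Pi S_A$ is thus a Lipschitz function of $R_{AA}$ with constant $4$. It is an analytic contraction for complex $|\rho|<1$ and vanishes at $\rho=0$, so $\|S_A\|\le\rho$.

(ii) Averaging over the common phase gives $\langle|Re_h|^2\rangle=\langle|R^*e_h|^2\rangle=(1-\rho^2)^{-1}\le1/\eta$.

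(iii) If $Z$ has bounded size and $\|Z\|<1$, then $\int_0^{2\pi}\|(1-e^{i\phi}Z)^{-1}\|^{1/2}d\phi\le C$. Indeed, $f(z)=x^*(1-zZ)^{-1}x$ has a positive real part, so $|f|^{1/2}\le\sqrt2\,{\rm Re}\,f^{1/2}$. The mean value property and polarization give the bound.

Define the reflection amplitudes $r_h=(S_{\{h,\bar h\}})_{hh}$ and their mean square $\Lambda=B^{-1}\sum_h|r_h|^2$.

{\it Step 1: resampling.} Fix a joint with ports $v_1,\dots,v_d$, and put $u_i=\bar v_i$. Take two independent uniform ports $w_1,w_2$. In this appendix $A_0=\{v_i,u_i\}_{i\le d}$, $A_j=\{w_j,\bar w_j\}$ and $A=A_0\cup A_1\cup A_2$. We condition on these $2d+4$ ports being distinct, which has probability $1-O(1/B)$.

Let $\mathcal F$ be generated by the set $A$ and by the pairing and phases outside it. Given $\mathcal F$, the list $(u_1,\dots,u_d,w_1,\bar w_1,w_2,\bar w_2)$ is a uniform ordering of a known set, and the phases in $A$ are independent and uniform. Moreover $S_A=\rho\sigma\oplus S'$, with $S'$ determined by $\mathcal F$.

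Resample the ordering and these phases to obtain $\hat U,\hat R,\hat\Lambda$. Then $R-\hat R=\rho R(U-\hat U)\hat R$, and $U-\hat U$ has a bounded number of nonzero entries. Facts (i), (ii) and the Cauchy--Schwarz inequality give $\E|\Lambda-\hat\Lambda|\le C\epsilon^2$. So for a fixed Lipschitz function $\chi$ with values in $[0,1]$,
\begin{equation}\label{chi}
\E|\chi(\Lambda)-\bar\chi|\le C\epsilon^2,\qquad\bar\chi=\E[\chi(\Lambda)|\mathcal F].
\end{equation}

{\it Step 2: transmission is small.} By (ii), the entries of $R$ between different sets $A_j$ have mean square at most $C\epsilon^2$. By (i),
\begin{equation}\label{block}
\E\|S_A-S_{A_0}\oplus S_{A_1}\oplus S_{A_2}\|\le C\epsilon .
\end{equation}
In particular $\E|S'_{w_1w_2}|\le C\epsilon$ and $\E|S'_{w_jw_j}-r_{w_j}|\le C\epsilon$. Because the ordering is uniform, all off-diagonal entries of $S'$ have mean modulus at most $C\epsilon$. The same then holds for those of $S_{A_1}$. Also $\E\|S_{A_0}-S^0\|\le C\epsilon$, where $S^0=\rho\sigma\oplus{\rm diag}(S'_{u_ju_j})$.

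{\it Step 3: reflection contracts.} Put $R^0=(1-e^{i\theta}\Pi S^0)^{-1}$. Let $r^0_i$ be obtained from $R^0$ in the way $r_{v_i}$ is obtained from $R_{A_0A_0}$. By (i) and the resolvent identity,
\[
|r_{v_i}-r_i^0|\le\min\big(2,\;4\|R_{A_0A_0}\|\,\|S_{A_0}-S^0\|\,\|R^0\|\big).
\]
Bound the minimum by $C$ times the fifth root of the product. Apply H\"older's inequality with exponents $5/2,5,5/2$, and use (iii) for the common phase on $A_0$. This gives $\E|r_{v_i}-r_i^0|\le C\epsilon^{1/5}$.

Explicitly, $r_i^0=[(1-\rho\sigma\zeta)^{-1}\rho\sigma]_{ii}$, where $\zeta$ is diagonal, $\zeta_i=0$, and $\zeta_j=e^{2i\theta_{v_j}}S'_{u_ju_j}$ for $j\ne i$. This is the reflection amplitude of a passive joint, so it is bounded by $1$ on the polydisc $|\zeta_j|\le1$. The squared moduli of its Taylor coefficients thus sum to at most $1$. Since $\sigma$ has zero diagonal, the only terms involving fewer than two variables are $\rho^2\sigma_{ij}\sigma_{ji}\zeta_j$. Hence the mean of $|r_i^0|^2$ over the phases in $A_0$ is at most
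\[
\sum_j|\sigma_{ij}\sigma_{ji}|^2|S'_{u_ju_j}|^2+\sum_{j<l}|S'_{u_ju_j}|^2|S'_{u_lu_l}|^2 .
\]
By Eq.~(\ref{matched}), $\kappa=\max_i\sum_j|\sigma_{ij}\sigma_{ji}|^2<1$.

Multiply by $\bar\chi$ and take expectations. The uniform ordering lets us replace $u_j,u_l$ by $w_1,w_2$, which sample the network independently. The joints are exchangeable, so $\E[\chi(\Lambda)\Lambda]=d^{-1}\sum_i\E[\chi(\Lambda)|r_{v_i}|^2]$ before the conditioning. Using Eqs.~(\ref{chi}) and (\ref{block}) and removing the conditioning, we get
\begin{equation}\label{self}
\E\big[\chi(\Lambda)\,\Lambda\,(1-\kappa-d^2\Lambda)\big]\le C\epsilon^{1/5}.
\end{equation}

{\it Step 4: continuity.} Let $0<\delta\le(1-\kappa)/6d^2$. Choose $\chi=1$ on $[\delta,2\delta]$ and $\chi=0$ above $3\delta$. Equation (\ref{self}) gives
\[
\Pr(\delta\le\Lambda\le2\delta)\le C_\delta(B\eta)^{-1/10}.
\]
By (i) and Cauchy's estimate, $|dr_h/d\rho|\le1/\eta$, so $|d\Lambda/d\ln\eta|\le2$. Also $\Lambda=0$ at $\eta=1$. If $\Lambda\ge\delta$ at $\eta$, then $\Lambda\in[\delta,2\delta]$ at one of the points $\eta e^{j\delta/2}\le1$, $j\ge0$. Summing a geometric series gives $\Pr(\Lambda\ge\delta)\le C'_\delta(B\eta)^{-1/10}$.

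Together with Step 2 this shows that $S_{\{h,\bar h\}}\to0$ for a uniform port $h$. So the block of $R$ on its edge tends to $1$. The blocks between independently chosen edges tend to $0$ by (ii). $\square$

\section{Proof of Lemma 2}

Regard $\mathcal X=\C^{d\times p}$ and $\mathcal Y=\C^{2\times p}$ as real Euclidean spaces. Define $J_i:\mathcal X\to\mathcal Y$ by $J_ix=(x_i,(\sigma x)_i)$. Unitarity and $\sigma_{ii}=0$ give
\begin{equation}\label{frame}
J_iJ_i^*=1,\qquad\sum_iJ_i^*J_i=2,\qquad J_iJ_j^*(a,b)=(\bar\sigma_{ji}b,\sigma_{ij}a)\quad(i\ne j).
\end{equation}
Let $\mathcal G$ be the group generated by the swap $(a,b)\to(b,a)$ and by the rotations $(a,b)\to(e^{i\phi}a,e^{-i\phi}b)$, with a separate angle for each replica.

For a $B\times p$ matrix $Y$, let $\nu_Y$ be the empirical law on $\mathcal X$ of its $n$ vertex blocks. The laws $\nu_X$ have bounded second moments, so they lie in a weakly compact set. Call $\nu$ attainable if $\limsup_n\Pr(\nu_X\in\mathcal O)>0$ for every neighborhood $\mathcal O$ of $\nu$. By compactness, $\nu_X$ approaches the set of attainable laws in probability. So it suffices to study one attainable $\nu$.

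Let $\gamma_t$ be the circular Gaussian law with variance $t>0$ per complex entry. Let $f$ be the density of $\nu*\gamma_t$, and $g_i$ the density of its image under $J_i$. Put $g=d^{-1}\sum g_i$, and let $\bar g$ be the average of $g$ over $\mathcal G$. These densities are smooth, positive and bounded, with finite second moments. With the entropy $\mathcal H(f)=-\int f\ln f$, Steps 1 and 2 prove
\begin{equation}\label{entropy}
\mathcal H(f)\ge\frac d2\,\mathcal H(\bar g).
\end{equation}

Fix $\rho<1$ and put $\lambda=t(1-\rho^2)$. For a large constant $C_0$ and a neighborhood $\mathcal O$ of $\nu*\gamma_t$ define
\[
\Omega=\{Y:\|Y\|^2\le C_0B,\ \nu_Y\in\mathcal O\},\qquad
\mathcal Z=(\pi\lambda)^{-Bp}\int_\Omega e^{-\|(1-\rho U)Y\|^2/\lambda}\,dY .
\]

{\it Step 1: lower bound on $\E\mathcal Z$.} Substitute $Y=X+\sqrt\lambda(1-\rho U)^{-1}Z$, and put $w=(1-\rho U)X/\sqrt\lambda$. With a standard complex Gaussian matrix $Z$, and with the determinant taken on $\C^{Bp}$,
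\[
\mathcal Z=|\det(1-\rho U)|^{-2}e^{-\|w\|^2}\,\E_Z\big[\mathbf 1_\Omega(Y)\,e^{-2{\rm Re\,tr}\,w^*Z}\big].
\]
Here $\|w\|^2\le(1-\rho)pB/t+o(B)$, and ${\rm tr}\,w^*Z$ is of order $\sqrt B$.

For each fixed $l$, the fraction of joints within distance $l$ of a cycle of length at most $l$ tends to zero in probability. At all other joints the diagonal block of $U^l$, $l\ge1$, vanishes, because there is no backscattering. Expanding the logarithm gives $\ln|\det(1-\rho U)|=o(B)$.

Each column of $Y-X$ has covariance $t\sum_{l\in\mathbb Z}\rho^{|l|}U^l$. For the same reason, its diagonal blocks are $t+o(1)$ at all but $o(n)$ joints. Its norm is bounded, so by the Gaussian Poincar\'e inequality the integral of a Lipschitz function against $\nu_Y$ has variance $O(1/n)$. Thus $\nu_Y$ approaches $\nu_X*\gamma_t$. If $\nu_X$ is close enough to $\nu$, then $Y\in\Omega$ with probability tending to one. As $\nu$ is attainable, for every $\mathcal O$
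\begin{equation}\label{lower}
\limsup_n\frac1n\ln\E\mathcal Z\ge-\frac{(1-\rho)dp}t .
\end{equation}

{\it Step 2: upper bound on $\E\mathcal Z$.} The set $\Omega$ is not random. Put $y_h=(Y_h,(\Sigma Y)_h)$. Averaging over the phases gives $\E\mathcal Z=\int_\Omega\E\prod_{\rm edges}\mathcal K(y_h,y_{\bar h})\,dY$, where for $y=(a,b)$ and $y'=(a',b')$
\[
\mathcal K(y,y')=(\pi\lambda)^{-2p}\Big\langle e^{-(|a-\rho e^{i\theta}b'|^2+|a'-\rho e^{i\theta}b|^2)/\lambda}\Big\rangle,
\]
with one uniform phase for each replica. Fix $\epsilon>0$, and put
\[
u=(\bar g+\epsilon)^{1/2},\qquad\mathcal K'(y,y')=\frac{\mathcal K(y,y')}{u(y)u(y')},\qquad
I_\rho=\iint\mathcal K'(y,y')g(y)g(y')\,dy\,dy' .
\]
For any $\delta>0$ and small enough $\mathcal O$, the following bounds hold, the last two for all $Y\in\Omega$:
\begin{gather*}
{\rm Vol}\,\Omega\le e^{n[\mathcal H(f)+\delta]},\qquad
\prod_hu(y_h)\le e^{B[\int g\ln u+\delta]},\\
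\E\prod_{\rm edges}\mathcal K'(y_h,y_{\bar h})\le e^{o(B)}(I_\rho+\delta)^{B/2}.
\end{gather*}

For the first bound take $f_1=f+\delta_1e^{-|x|}$ with small $\delta_1$. The function $\ln f_1$ is continuous and grows at most linearly, and second moments are bounded on $\Omega$. So the product of $f_1$ over the vertex blocks is at least $e^{-n[\mathcal H(f)+\delta/2]}$ on $\Omega$, while its integral is $(1+C\delta_1)^n$.

The second bound holds because $\ln u$ is bounded and continuous.

For the third, partition $\mathcal Y$ into finitely many cells with null boundaries, say $r$ of them. Choose the cells so that the bounded continuous function $\mathcal K'$ has a majorant, constant on products of cells, whose integral against $g\otimes g$ is at most $I_\rho+\delta/2$. A uniform pairing is obtained by ordering the ports at random and pairing consecutive ones. The sequence of cell labels is then an independent sample from the empirical frequencies, conditioned on reproducing them exactly. That condition has probability at least $(B+1)^{-r}$. Dropping it gives the third bound.

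Now let $\hat g$ be the average of $g$ over the rotations. The kernel $\mathcal K'$ is invariant under rotations of either argument, so $g$ may be replaced by $\hat g$ in $I_\rho$. Gaussian smoothing and dilation are continuous in $L^2$, and $\hat g/u\in L^2$. Therefore
\[
\lim_{\rho\to1}I_\rho=\int\frac{\hat g(a,b)\,\hat g(b,a)}{\bar g(a,b)+\epsilon}\,da\,db\le\int\bar g=1,
\]
where we used $2\bar g(a,b)=\hat g(a,b)+\hat g(b,a)$. Combine the three bounds with Eq.~(\ref{lower}), and let $\delta\to0$, $\rho\to1$, $\epsilon\to0$ in this order. Since $\int g\ln u=\int\bar g\ln u\to-\mathcal H(\bar g)/2$, Eq.~(\ref{entropy}) follows.

{\it Step 3: the reverse inequality.} This is the heat-flow argument of Refs.~\cite{CCE,BS}. Let $\mathcal I(f)=\int f|\nabla\ln f|^2$ be the Fisher information. The score $\nabla\ln g_i(J_ix)$ is the conditional mean of $J_i\nabla\ln f(x)$ given $J_ix$. By Eq.~(\ref{frame}), $\sum_i\mathcal I(g_i)\le2\mathcal I(f)$, with equality only if
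\begin{equation}\label{score}
J_i\nabla\ln f(x)=\nabla\ln g_i(J_ix)\quad\hbox{for all }i,x .
\end{equation}
De Bruijn's identity $d\mathcal H/dt=\mathcal I/4$ shows that $\frac12\sum_i\mathcal H(g_i)-\mathcal H(f)$ does not increase with $t$. It tends to zero as $t\to\infty$, because each entropy differs from that of the pure noise by $o(1)$. So it is nonnegative.

Furthermore, $d\,\mathcal H(\bar g)-\sum_i\mathcal H(g_i)=\sum_i\int g_i\ln(g_i/\bar g)\ge0$. By Eq.~(\ref{entropy}) both nonnegative quantities vanish for all $t$. Hence $g_i=\bar g$ for every $i$, and Eq.~(\ref{score}) holds.

{\it Step 4: the case of equality.} Let $\mathsf M(y)$ be the Hessian of $\ln\bar g$. Differentiate Eq.~(\ref{score}) and use the symmetry of the Hessian of $\ln f$. This gives $\mathsf M(J_ix)J_iJ_j^*=J_iJ_j^*\mathsf M(J_jx)$. For $i\ne j$ we have $\|J_iJ_j^*\|<1$ by Eq.~(\ref{matched}), so $x\mapsto(J_ix,J_jx)$ is onto. Thus
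\begin{equation}\label{comm}
\mathsf M(y)\,J_iJ_j^*=J_iJ_j^*\,\mathsf M(y')\quad\hbox{for all }y,y' .
\end{equation}
Choose $i,j$ with $\sigma_{ij}\ne0$. Then $\mathsf M(y)$ is independent of $y$ on the vectors $(0,b)$. By swap invariance the same holds on the vectors $(a,0)$. So $\mathsf M$ is constant and $\bar g$ is Gaussian.

The group $\mathcal G$ contains the sign change of each replica, so $\bar g$ is centered and the replicas are independent. Within a replica, $\mathcal G$ acts as $O(2)$ on $(c,s)=T(a,b)$, so $c$ and $s$ are independent and identically distributed.

Finally, suppose that $\sigma_{ij}\ne\sigma_{ji}$ for some $i,j$. The maps $\mathsf C_z(a,b)=(\bar zb,za)$ are real multiples of elements of $\mathcal G$, so they commute with $\mathsf M$. We have $J_iJ_j^*=\mathsf C_z+i\mathsf C_{z'}$, with $z=(\sigma_{ij}+\sigma_{ji})/2$ and $z'=(\sigma_{ij}-\sigma_{ji})/2i\ne0$. By Eq.~(\ref{comm}), $\mathsf M$ commutes with multiplication by the imaginary unit, so $\bar g$ is circular.

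Dividing the characteristic function of $\bar g$ by that of $\gamma_t$ transfers all these properties to the image of $\nu$ under each $J_i$. $\square$

\begin{thebibliography}{99}
\bibitem{Kottos} T. Kottos and U. Smilansky, Phys. Rev. Lett. {\bf 79}, 4794 (1997); Ann. Phys. {\bf 274}, 76 (1999).
\bibitem{Hul} O. Hul {\it et al.}, Phys. Rev. E {\bf 69}, 056205 (2004).
\bibitem{BGS} O. Bohigas, M. J. Giannoni, and C. Schmit, Phys. Rev. Lett. {\bf 52}, 1 (1984).
\bibitem{Blumel} R. Bl\"umel and U. Smilansky, Phys. Rev. Lett. {\bf 64}, 241 (1990).
\bibitem{ASSW} M. Aizenman, H. Schanz, U. Smilansky, and S. Warzel, Acta Phys. Pol. A {\bf 132}, 1699 (2017).
\bibitem{SS} H. Schanz and U. Smilansky, St. Petersburg Math. J. {\bf 30}, 591 (2019).
\bibitem{BCLS} G. Berkolaiko, G. Cox, Y. Latushkin, and S. Sukhtaiev, arXiv:2311.06701.
\bibitem{YBS} V. Yunko, M. Bia{\l}ous, and L. Sirko, arXiv:2010.15397.
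\bibitem{Review} {\it Microwave networks from random-matrix statistics to isoscattering non-isospectral graphs}, arXiv:2612.12875.
\bibitem{AM} I. L. Aleiner and K. A. Matveev, Phys. Rev. Lett. {\bf 80}, 814 (1998).
\bibitem{DSSW} B. Dietz, H. Schanz, U. Smilansky, and H. Weidenm\"uller, arXiv:2008.09211.
\bibitem{GA} S. Gnutzmann and A. Altland, Phys. Rev. Lett. {\bf 93}, 194101 (2004); Z. Pluha\v r and H. A. Weidenm\"uller, arXiv:1407.1148.
\bibitem{BG} G. Berkolaiko and S. Gnutzmann, arXiv:2604.12690.
\bibitem{MO} A. Maltsev and M. Osman, arXiv:2607.02356.
\bibitem{HSW} J. M. Harrison, U. Smilansky, and B. Winn, J. Phys. A {\bf 40}, 14181 (2007).
\bibitem{HHW} Y. He, J. Huang, and X. Wang, arXiv:2610.08127.
\bibitem{OAI} OpenAI, {\it GOE bulk universality for fixed-degree random regular graphs} and {\it Fixed-energy universality for weak Anderson disorder on random regular graphs}, preprints, github.com/openai/math (2026).
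\bibitem{BS} \'A. Backhausz and B. Szegedy, Ann. Probab. {\bf 47}, 1677 (2019).
\bibitem{Barra} F. Barra and P. Gaspard, J. Stat. Phys. {\bf 101}, 283 (2000).
\bibitem{Brouwer} P. W. Brouwer, Phys. Rev. B {\bf 51}, 16878 (1995).
\bibitem{Mehta} M. L. Mehta, {\it Random Matrices}, 3rd ed. (Elsevier, Amsterdam, 2004).
\bibitem{BHY} R. Bauerschmidt, J. Huang, and H.-T. Yau, Commun. Math. Phys. {\bf 369}, 523 (2019).
\bibitem{CCE} E. A. Carlen and D. Cordero-Erausquin, Geom. Funct. Anal. {\bf 19}, 373 (2009).
\end{thebibliography}

\end{document}
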